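\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\up}{{\uparrow}}
\newcommand{\down}{{\downarrow}}

\title{A $(2-c)$-Approximation for Makespan Scheduling with Precedence Constraints on a Fixed Number of Related Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A basic scheduling problem asks to run $n$ jobs of arbitrary sizes on $m$ machines of different speeds, subject to a precedence order and without preemption, so that the makespan is minimized. The best published approximation ratio is $O(\log m/\log\log m)$. No ratio independent of $m$ was known, even if the exponent of the running time may depend on $m$.

We prove that there is an absolute constant $c>0$ such that, for every fixed $m$, a $(2-c)$-approximation can be computed in polynomial time. On the way we give a short proof of a $(2+\eps)$-approximation in time $n^{O(m^2/\eps^4)}$, which also yields a constant ratio for total weighted completion time. The algorithms are dynamic programs. Their analysis cuts an optimal schedule recursively and moves sets of jobs with short chains to the cuts, after which every subproblem is determined by a constant number of jobs.
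\end{abstract}

\section{Introduction}

The study of approximation algorithms for scheduling goes back to Graham's analysis of list scheduling~\cite{Gra66}. A set $J$ of $n$ jobs with sizes $p_j>0$ has to be run without interruption on $m$ machines, and a partial order prescribes that $j$ cannot start before every job $i\prec j$ has finished. The objective is the \emph{makespan}, or length, of the schedule. On identical machines, never idling while a job is available gives the ratio $2-\frac1m$.

This paper is about \emph{related} machines, where machine $i$ has a speed $s_i$ and needs time $p_j/s_i$ for job $j$. The problem is written $Q\mid\mathrm{prec}\mid C_{\max}$, with $Qm$ in the first field if $m$ is fixed. Here list scheduling has an unbounded ratio. Jaffe~\cite{Jaf80} obtained the ratio $O(\sqrt m)$. Chudak and Shmoys~\cite{CS99} obtained $O(\log m)$, also for total weighted completion time, and Li~\cite{Li17} improved both bounds to $O(\log m/\log\log m)$. Whether a constant is possible is the second of the ten open problems of Schuurman and Woeginger~\cite{SW99}. If $m$ is part of the input, then under suitable hardness hypotheses no constant is possible~\cite{BN15}, and even identical machines allow no constant below $2$~\cite{Sve10}.

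These lower bounds need many machines. Levey and Rothvoss~\cite{LR16} showed that fixing $m$ makes a great difference for unit jobs on identical machines: an LP hierarchy gives a $(1+\eps)$-approximation in slightly more than quasi-polynomial time. Their result was accelerated and simplified~\cite{Gar18,Li21,DW22}, and exact algorithms followed. The first was subexponential~\cite{NSW25}, and recent preprints give polynomial ones for $m=3$~\cite{Ope26} and for every fixed $m$~\cite{Jan26}. Levey and Rothvoss close by asking about jobs of arbitrary size, where two identical machines are already $\mathbf{NP}$-hard~\cite{Ull75}. Kulkarni, Li, Tarnawski and Ye~\cite{KLTY20} handled arbitrary sizes on identical machines if jobs may be preempted. For $Qm\mid\mathrm{prec}\mid C_{\max}$ we know of no earlier result that profits from fixing $m$.

There are two obstacles. The first is that machine loads and chain lengths, the lower bounds behind Graham's argument, are too weak for related machines. Consider the following version of an example from~\cite{CS99}. For $g=1,\dots,k$ take $k^{2g}$ machines of speed $k^{-g}$ and a block of $k^{2g+1}$ jobs of size $k^{-g-1}$, and let each block precede the next. If block $g$ is assigned to the machines of speed $k^{-g}$, then every machine load and every chain takes time $1$. But each block needs time at least $\frac12$ in any schedule, so the optimum is at least $k/2=\Omega(\log m/\log\log m)$.

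The second obstacle is that the method of~\cite{LR16} sets flexible jobs aside and later puts them into the holes of a recursively built schedule. This needs interchangeable jobs: one long job does not fit into many short holes.

\subsection{Our Contribution}

Let $S$ be the total speed and $p(J)$ the total size. Running times are stated up to a factor polynomial in the input length. Our first result replaces the longest chain in Graham's bound by the optimum itself.

\begin{theorem}\label{thm:load}
For $0<\eps\le 1$, one can compute in time $n^{O(m^2/\eps^4)}$ a schedule on $m$ related machines of length at most
\[
\OPT+(1+\eps)\,\frac{p(J)}{S}\ \le\ (2+\eps)\,\OPT .
\]
\end{theorem}

Our main result goes below the factor $2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for every fixed $m$, the problem $Qm\mid\mathrm{prec}\mid C_{\max}$ has a deterministic polynomial-time $(2-c)$-approximation.
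\end{theorem}

\begin{theorem}\label{thm:weighted}
The problem $Qm\mid\mathrm{prec}\mid\sum w_jC_j$ has a $37$-approximation in time $n^{O(m^2)}$.
\end{theorem}

Thus the question of Schuurman and Woeginger has a positive answer for every fixed number of machines, with a constant that does not depend on that number. We do not obtain the approximation scheme that~\cite{LR16} asks about. The constant $c$ is small and not optimized, and the exponent in Theorem~\ref{thm:main} is a very large function of $m$.

Several ingredients come from earlier work. Dynamic programming over job sets described by a few predecessor and successor cones is the basis of~\cite{NSW25,Ope26,Jan26}. Separating jobs with short chains, choosing a scale at which little volume is lost, and reassigning jobs by Hall's theorem and earliest deadline first all follow~\cite{LR16}. Section~\ref{sec:idle} uses random delays in the spirit of~\cite{SSW94}. The main new points are Lemma~\ref{lem:strip}, the way its error is charged to large jobs, and the use of jobs with short chains to occupy whole machines instead of holes.

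\section{Short Chains and Simple Sets}

We number the jobs so that $i\prec j$ implies $i<j$. For $W\subseteq J$, let $p(W)$ be its total size, and let its \emph{height} $h(W)$ be the largest total size of a chain in $W$. For a set $M$ of machines, $s(M)$ is its total speed. In a schedule, job $j$ occupies an open time interval $I_j$, and it \emph{runs at} $t$ if $t\in I_j$. At most $m$ jobs run at any time.

A set $B\subseteq W$ is an \emph{ideal} of $W$ if it contains all jobs of $W$ that precede one of its members. The complement of an ideal is a \emph{filter}. A set is \emph{convex} if it contains every job of $J$ that lies between two of its members. We write $\up X$ for $X$ together with all its successors, and $\down X$ for $X$ together with all its predecessors.

A set is \emph{$D$-simple} if it equals $U\cap V$, where $U\in\{J,\up X\}$ and $V\in\{J,\down Y\}$ for sets $X,Y$ of at most $D$ jobs. There are $n^{O(D)}$ such sets, and they are convex. We use two ways to recognize them.
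\begin{itemize}
\item A convex set with at most $D$ minimal and at most $D$ maximal elements is $D$-simple: take these elements as $X$ and $Y$.
\item An ideal of a $D$-simple set is $D$-simple if it has at most $D$ maximal elements: keep $U$ and take these elements as $Y$. The same holds for a filter with at most $D$ minimal elements.
\end{itemize}

\emph{List scheduling} starts the available job of lowest index on the idle machine of lowest index whenever both exist.

\begin{lemma}[Graham]\label{lem:list}
Let $B$ be list scheduled on machines that become available at arbitrary times. There is a chain in $B$ such that, whenever an available machine is idle before $B$ is finished, a job of the chain is running.
\end{lemma}

\begin{proof}
Begin with the job that finishes last, and repeatedly add the predecessor of the current job that finishes last. When no job of this chain is running, its next job is available, so no available machine is idle.
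\end{proof}

In particular, if all speeds are at least $1$, list scheduling $B$ on $M$ takes time at most $p(B)/s(M)+h(B)$, and also at most $p(B)$.

The next lemma makes any set of jobs narrow at one end, by removing a part that is highly parallel up to an error much smaller than one job.

\begin{lemma}\label{lem:strip}
Let $R$ be a set of jobs of size at most $p$, and let $K\ge1$ and $q>0$. Then $R$ has an ideal $B$ with $h(B)\le p(B)/K+q$ such that $R\setminus B$ has at most $K(1+p/q)$ minimal elements. The mirror statement, with a filter and maximal elements, also holds.
\end{lemma}

\begin{proof}
Let $e_j$ be the largest total size of a chain in $R$ that ends with $j$. For $u\ge0$ the set $B(u)=\{j\in R: e_j\le u\}$ is an ideal of height at most $u$. The minimal elements of $R\setminus B(u)$ are the jobs with $e_j-p_j\le u<e_j$.

Choose $u_0\ge0$ to maximize $p(B(u))-Ku$. Comparison with $u=0$ gives $u_0\le p(B(u_0))/K$. Comparison with $u=u_0+q+p$ shows that the jobs with $u_0<e_j\le u_0+q+p$ have total size at most $K(q+p)$. Only these jobs can be minimal for some $u\in[u_0,u_0+q]$, and job $j$ is minimal for a set of values $u$ of measure at most $p_j$. By averaging, some $u\in[u_0,u_0+q]$ has at most $K(q+p)/q$ minimal elements. Take $B=B(u)$.
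\end{proof}

We fix one such $B$ for every choice of $R,K,q$ and call it the \emph{bottom} of $R$. The mirror statement defines the \emph{top}. To \emph{trim} a convex set means to remove its bottom and then the top of the remainder. What is left is convex and has at most $K(1+p/q)$ minimal and at most as many maximal elements.

Several proofs replay a schedule against a \emph{clock} that can be paused, while started jobs keep running. A job of duration at most $d$ that starts when the clock shows $u$ is then finished when the clock reaches $u+d$.

\section{An Overview}\label{sec:overview}

We first reduce Theorem~\ref{thm:main} to instances with bounded speeds and well separated sizes. Let $1/\eps\ge2$ be an integer and put
\[
\eta=\eps^2,\qquad \mu=(4/\eta)^{1/\eta},\qquad \gamma=\eps/\mu,\qquad \Lambda=\gamma^{1-1/\eps},\qquad \lambda=\Lambda/\eps^3 .
\]
An instance is \emph{banded} if there is a set of thresholds $\beta$ such that every size lies in one of the disjoint \emph{bands} $(\beta,\Lambda\beta]$, and no size lies in any $(\gamma\beta,\beta]$. Our main technical theorem is the following. In its statement and in Sections~\ref{sec:plans} and~\ref{sec:account}, the $O$-notation hides factors that depend only on $m$ and $\sigma$.

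\begin{theorem}\label{thm:tech}
There is an absolute constant $\xi\in(0,1)$ with the following property. For fixed $m,\sigma,\eps$ and any banded instance with speeds in $[1,\sigma]$, one can compute in polynomial time a schedule of length at most
\[
\OPT+(1-\xi)\,\frac{p(J)}{S}+O(\eps)\,p(J).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sort the speeds as $s_1\ge\dots\ge s_m$ and put $\eps_0=\xi/8$. Let $k$ be the first index with $s_{k+1}<\eps_0s_k/m$, or $k=m$ if there is none. In an optimal schedule, the jobs on the machines after $k$ have total size at most $\eps_0s_k\OPT$. Remove them and reinsert them one at a time. A job $j$ starts at the moment when its last scheduled predecessor finishes, on the same machine, or at time $0$ on machine $1$ if it has no such predecessor. All other jobs that start at or after this moment are delayed by the duration of $j$. Since $\prec$ is transitive, the schedule stays feasible, and it grows by at most $p_j/s_k$. So keeping only the first $k$ machines costs a factor $1+\eps_0$. After scaling, their speeds lie in $[1,\sigma]$ with $\sigma=(m/\eps_0)^m$.

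Next, divide the sizes into the classes $(\gamma^{i+1},\gamma^i]$ for $i\in\mathbb Z$. For some residue $r$, the classes with $i\equiv r\pmod{1/\eps}$ have total size at most $\eps\,p(J)$. Round the sizes in these classes down to $\gamma^{i+1}$. The instance is now banded, with the thresholds $\gamma^i$ for $i\equiv r$, and we apply Theorem~\ref{thm:tech}. Restoring the size of a job $j$, and delaying all jobs that start at or after its old completion time, costs at most $p_j$.

The total size is at most $S$ times the optimum, so the ratio is at most $(1+\eps_0)(2-\xi+O(\eps))$. If $\eps$ is small enough in terms of $m$, this is at most $2-\xi/2$.
\end{proof}

The proof of Theorem~\ref{thm:tech} has four steps.
\begin{itemize}
\item \textbf{Step 1.} We prove Theorem~\ref{thm:load}. Jobs that prevent a short description of a subproblem are moved into pauses of the optimal schedule. The pauses waste almost no capacity. Between them, however, almost all capacity may be idle, which is why the ratio is $2$.
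\item \textbf{Step 2.} Using Step 1 as a subroutine, we run any job set on a group of fast machines with less idle capacity. This takes a constant factor longer. The result is a net gain if a large set of unrelated jobs with short chains keeps the other machines busy.
\item \textbf{Step 3.} We define a second dynamic program. It splits a simple set into a constant number of stages, each solved either recursively or by Step 2.
\item \textbf{Step 4.} We show that this program realizes the gain of Step 2 for all but a negligible part of the volume that has to be moved.
\end{itemize}
The recursion can be deep, so we cannot afford to lose a factor $1+\eps$ on each level. Every error is therefore charged to jobs that leave the recursion at that moment.

\section{Step (1) --- Matching the Optimum up to the Load}\label{sec:load}

Let $\eps\le\frac12$ and $L=p(J)/S$. We compute a schedule of length at most $\OPT+(1+8\eps)L$, which gives Theorem~\ref{thm:load} after rescaling $\eps$. A machine is \emph{fast} if its speed is at least $\eps S/m$. The fast machines have total speed at least $(1-\eps)S$. In this section we put
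\[
K=m/\eps^2,\qquad D=\lceil K(K+1)\rceil+2m,\qquad \delta=\eps L/n .
\]
We pad the duration of job $j$ on machine $i$ to $\delta(\lfloor p_j/(s_i\delta)\rfloor+2)$. The total padding in any schedule is at most $2\eps L$. Hence there is a \emph{reference} schedule with padded durations, of length $T\le\OPT+2\eps L$, in which all start times are multiples of $\delta$.

\subsection{Cutting the Reference Schedule}

We build a binary tree. A \emph{node} is a pair $([a,b],W)$ in which every job of $W$ runs at some time in $(a,b)$. A job of $W$ is \emph{pinned} in the node if it runs at $a$ or $b$, and \emph{free} otherwise. The root is $([0,T],J)$, and a node without free jobs is a leaf.

In any other node, the \emph{pivot} $j^*$ is a largest free job. Choose a multiple $t$ of $\delta$ at which $j^*$ runs, and call it the \emph{cut}. Let $W^+$ be the set of jobs in $W$ that end after $t$, and let $X$ consist of those among them that run at $t$ or $b$. All jobs of $W^+\setminus\up X$ are free in the node, so their sizes are at most $p_{j^*}$. Let $B^+$ be the bottom of $W^+\setminus\up X$ with parameters $K$ and $q=p_{j^*}/K$. The right child is $([t,b],W^+\setminus B^+)$. The mirror construction gives a set $B^-$ and the left child. We call $B_t=B^-\cup B^+$ the \emph{bundle} at $t$.

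A free job either joins the bundle, or becomes pinned in both children, or stays free in exactly one child. Pinned jobs never join a bundle. The pivot becomes pinned, so the tree is finite and all pivots are different. The \emph{span} of a job is the point $t$ if it belongs to $B_t$, and its reference interval if it belongs to no bundle. The spans of the free jobs of a node lie in $[a,b]$.

\begin{lemma}\label{lem:tree}
The tree has the following properties.
\begin{enumerate}
\item[a)] The job set of every node is $D$-simple.
\item[b)] The heights of all bundles add up to at most $2p(J)/K$.
\item[c)] For every node $([a,b],W)$, the set $J\setminus W$ is the union of an ideal of $J$ whose spans end by $a$ and a filter of $J$ whose spans begin at $b$ or later.
\item[d)] If $i\prec j$, then the span of $i$ ends no later than the span of $j$ begins.
\end{enumerate}
\end{lemma}

\begin{proof}
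a) The set $B^+$ is an ideal of $W^+$, so the right child is a filter of $W$. Each of its minimal elements lies in $X$ or is minimal in $(W^+\setminus\up X)\setminus B^+$. By Lemma~\ref{lem:strip} there are at most $D$ of them. The left child is symmetric.

b) We have $h(B_t)\le(p(B_t)+2p_{j^*})/K$, and all bundles and pivots are disjoint.

c) The jobs of $W$ that are missing from the right child form an ideal of $W$. Each of them lies in $B_t$, or is pinned and ends by $t$, or is free in the left child. In all cases its span ends by $t$. Adding these jobs to the ideal of the node gives the ideal of the right child. The left child is symmetric.

d) This is clear if neither job is in a bundle. By symmetry, suppose that $j\in B_t$, and let $W$ be the set of the node with cut $t$. If $i\notin W$, then $i$ lies in the ideal from c), and we are done. Let $i\in W$. If $j\in B^-$, then $i$ ends before $t$. If $j\in B^+$, then $i\in B^+$ or $i\notin W^+$. In either case $i$ is missing from the right child, so its span ends by $t$.
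\end{proof}

\subsection{A Schedule with Pauses}

Run a clock from $0$ to $T$. When it reaches a cut $t$, pause it and list schedule $B_t$ on the fast machines, using each of them as soon as its current job has ended. The pause ends when $B_t$ is finished. A job outside the bundles starts on its reference machine when the clock shows its reference start time, after any pause at that time. Call this schedule $\Pi$. It is feasible by Lemma~\ref{lem:tree}.d.

\begin{lemma}
The clock reaches $T$ by time $\OPT+(1+8\eps)L$.
\end{lemma}

\begin{proof}
The clock runs for time $T\le\OPT+2\eps L$. At each moment of a pause, one of three things happens.
\begin{itemize}
\item Some job is in its padding. This takes total time at most $2\eps L$.
\item All fast machines are working. This takes total time at most $L/(1-\eps)\le(1+2\eps)L$.
\item A fast machine is idle and no job is in its padding. Then a fast machine works on the chain that Lemma~\ref{lem:list} gives for the bundle. By Lemma~\ref{lem:tree}.b this takes total time at most $\frac{2p(J)}{K}\cdot\frac{m}{\eps S}=2\eps L$.\qedhere
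\end{itemize}
\end{proof}

\subsection{Finding the Schedule}

Since $\OPT\le mL$, we only need the multiples of $\delta$ in $[0,(m+5)L]$ as times. A \emph{table entry} is a tuple $(W,X,u,v)$. Here $W$ is $D$-simple, $X\subseteq W$ is a set of at most $2m$ jobs with prescribed machines and start times, and $u\le v$ are times. A \emph{solution} is a feasible schedule of $W$ that places $X$ as prescribed and runs $W\setminus X$ within $[u,v]$.

We process the entries by increasing $|W\setminus X|$ and store at most one solution for each. Entries with $W=X$ are checked directly. For any other entry, we try all pairs $(W_1,X_1,u,u')$ and $(W_2,X_2,v',v)$ that already have stored solutions. We overlay these two solutions and list schedule $W\setminus(W_1\cup W_2)$ from time $u'$, using each fast machine once the jobs of $X_1\cap X_2$ on it have ended. If the result is a solution, we store it. The output is the solution of $(J,\emptyset,0,v)$ with the least $v$. There are $n^{O(D)}(mn/\eps)^{O(m)}$ entries, so the running time is $n^{O(m^2/\eps^4)}$.

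To see that the output is good enough, associate an entry with each node $([a,b],W)$. Its set $X$ consists of the pinned jobs, placed as in $\Pi$. Its interval $[u,v]$ lasts from the moment the clock leaves $a$ to the moment it reaches $b$. In $\Pi$ the free jobs run within $[u,v]$, and by Lemma~\ref{lem:tree}.c every job outside $W$ ends by $u$ or starts at $v$ or later. Hence \emph{any} solution of the entry can be substituted into $\Pi$, and $\Pi$ remains feasible.

We claim that the entry of every node receives a solution. This is clear for leaves. For another node, substitute the stored solutions of its two children into $\Pi$. The only earlier jobs that can still be running during the pause at $t$ are pinned in both children, so the algorithm reproduces the positions of $B_t$. It therefore finds the restriction of the modified $\Pi$ to $W$, which is a solution. The claim for the root proves Theorem~\ref{thm:load}.\qed

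\section{Step (2) --- Reducing Idle Capacity}\label{sec:idle}

If a job set has a schedule of length $\Delta$ on $M$, then the schedule of Step 1 may leave a capacity of about $s(M)\Delta$ unused. We now save a quarter of this by using fewer machines.

\begin{lemma}\label{lem:idle}
There is an absolute constant $C_0\ge1$ with the following property. Given a job set $P$ and a machine set $M$, one can compute in time $n^{O(m^2)}$ a set $N\subseteq M$ and a schedule of $P$ on $N$ whose length $\ell$ satisfies
\[
\ell\le C_0\Delta\qquad\text{and}\qquad s(N)\,\ell\le p(P)+\tfrac34\,s(M)\Delta,
\]
where $\Delta$ is the optimal makespan of $P$ on $M$.
\end{lemma}

\begin{proof}
Let machine $1$ be the fastest in $M$, and let $y>0$ be a small absolute constant chosen below. Recall that $p(P)\le s(M)\Delta$. If $s_1\ge y\,s(M)/48$, we run $P$ on machine $1$ alone, without idling, in time at most $48\Delta/y$. Otherwise let $N$ be the smallest set of fastest machines with $s(N)\ge y\,s(M)$. Then $s(N)\le2y\,s(M)$ and $s_1\le s(N)/48$.

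For $k\ge1$, let class $k$ consist of the $n_k$ machines of $N\setminus\{1\}$ with speed in $(2^{-k}s_1,2^{1-k}s_1]$. Call the class \emph{big} if $n_k\ge12k$. The other classes have total speed at most $\sum_k12k\,2^{1-k}s_1=48s_1$. For a big class, let $A_k$ be the set of its $\lceil n_k/4\rceil\le\frac5{16}n_k$ slowest machines. Let $A$ consist of machine $1$ and all sets $A_k$, and put $B=N\setminus A$. Then $s(A)\le s(N)/3$, and so $s(N)\le\frac32s(B)$.

\emph{Claim: $P$ has a schedule on $M\setminus B$ of length at most $C_1\Delta$, for an absolute constant $C_1$ that does not depend on $y$.}

Stretch an optimal schedule by the factor $32$, so that a job of duration $d$ gets a window of length $32d$. Replay the windows against a clock as follows.
\begin{itemize}
\item A job from $M\setminus N$ starts on its own machine at the beginning of its window.
\item For a job from machine $1$ or from a class that is not big, we pause the clock at the beginning of the window and run the job on machine $1$. These pauses take time at most $49\Delta$.
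\item A job from a big class $k$ divides its window into $16$ slots of length $2d$ and picks one independently at random. At the beginning of the slot we pause the clock until a machine of $A_k$ is idle, and start the job there. Its duration is at most $2d$.
\end{itemize}
Every job runs while the clock is in its window, so the schedule is feasible.

Let $X_k(u)$ be the number of chosen slots of class $k$ that contain the clock value $u$. Define the \emph{position} of a running job as the beginning of its slot plus the time for which it has run. The position lies between the current clock value and the end of the slot. During a pause caused by class $k$, all machines of $A_k$ are busy, and the smallest position $u$ of their jobs lies in the slots of all these jobs. So at each moment of such a pause, the position of some job of class $k$ is moving at unit speed through the set $\{u:X_k(u)\ge n_k/4\}$. The pauses caused by class $k$ therefore take time at most
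\[
\int_0^{32\Delta}X_k(u)\,\mathbf 1[X_k(u)\ge n_k/4]\,du .
\]
The variable $X_k(u)$ is a sum of at most $n_k$ independent indicators of mean $1/16$. By the Chernoff bound, the integral has expectation at most $32\Delta\,n_k(e/4)^{n_k/4}$. As $n_k\ge12k$, the sum over the big classes is at most an absolute constant times $\Delta$. This proves the claim.

The algorithm applies Theorem~\ref{thm:load} with $\eps=1$ on $M\setminus B$ and gets a schedule of length at most $3C_1\Delta$. It replays this schedule against a clock. Jobs on $A$ stay on their machines. A job on $M\setminus N$ is started on a machine of $B$ instead, and the clock is paused until one is idle. Machines in $B$ are at least as fast as those in $M\setminus N$, so the result is a feasible schedule on $N$. All of $B$ is busy during the pauses, which gives $\ell\le3C_1\Delta+p(P)/s(B)$. With $y=1/(24C_1)$ we obtain
\[
s(N)\,\ell\le 6yC_1s(M)\Delta+\tfrac32p(P)\le p(P)+\tfrac34s(M)\Delta
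\]
and $\ell\le(3C_1+\frac{3}{2y})\Delta$.
\end{proof}

Now let $F$ be a set of jobs none of which is comparable to a job of $P$. The schedule $\textsc{Mix}(P,F,M)$ runs $P$ as in Lemma~\ref{lem:idle} and list schedules $F$, using $M\setminus N$ from time $0$ and $N$ from time $\ell$.

\begin{lemma}\label{lem:mix}
Let all speeds be at least $1$. Suppose that $P$ has a schedule of length at most $\Delta$ on $M$, and put $\varphi=C_0s(M)\Delta$. Then $\textsc{Mix}(P,F,M)$ has length at most
\[
\tfrac34\Delta+\frac{p(P)+\max\{p(F),\varphi\}}{s(M)}+h(F).
\]
\end{lemma}

\begin{proof}
Let $\ell'$ be the length. The capacity offered to $F$ is $s(M)\ell'-s(N)\ell$. If $\ell'=\ell$, this is at most $s(M)\ell\le\varphi$. Otherwise it is at most $p(F)+s(M)h(F)$ by Lemma~\ref{lem:list}. Add the bound on $s(N)\ell$ from Lemma~\ref{lem:idle}.
\end{proof}

\section{Step (3) --- Plans and Loose Jobs}\label{sec:plans}

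From now on the instance is banded and the speeds lie in $[1,\sigma]$. We fix a large integer $D=D(m,\sigma,\eps)$, whose size is determined in Section~\ref{sec:account}, and ``simple'' means $D$-simple. For every simple set $W$ and nonempty machine set $M$, the algorithm stores a schedule of $W$ on $M$. We denote its length by $f(W,M)$.

\subsection{The Dynamic Program}

A \emph{skeleton} for $(W,M)$ has stages $1,\dots,N$ with $N\le D$, each labelled \emph{recursive} or \emph{mixed}. It partitions $W$ as follows.
\begin{itemize}
\item There are at most $D$ \emph{explicit} jobs. Each holds one machine of $M$ during a range of consecutive stages, and the ranges on one machine are disjoint. Let $M_g$ be the set of machines in $M$ that are not held in stage $g$.
\item Each stage $g$ has a simple set $W_g$, its \emph{core}. The core is empty if $M_g=\emptyset$, and it differs from $W$ if the stage is recursive.
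\item The remaining jobs are \emph{loose}.
\end{itemize}
An explicit job belongs to all stages of its range. For a loose job $j$, let $r_j$ be the last stage that contains a non-loose predecessor of $j$, or $0$ if there is none. Let $d_j$ be the first stage that contains a non-loose successor of $j$, or $N+1$ if there is none.

A \emph{plan} is a skeleton together with a partition of the loose jobs into sets $E_1,\dots,E_{N+1}$ and sets $F_g$ for the mixed stages. We require that, among the loose jobs with a given pair $(r_j,d_j)$, each of these sets takes a contiguous range in the numbering. Hence there are only $n^{O(D^3)}$ plans.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textsc{Executing a plan}\smallskip\hrule\smallskip
For $g=1,\dots,N+1$:
\begin{enumerate}
\item[(1)] List schedule $E_g$ on the machines of $M$ that are not held by an explicit job whose range contains both $g-1$ and $g$. If $g=N+1$, stop.
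\item[(2)] Start the explicit jobs whose range begins with $g$.
\item[(3)] If $M_g\ne\emptyset$, run the stored schedule for $(W_g,M_g)$ in a recursive stage, and $\textsc{Mix}(W_g,F_g,M_g)$ in a mixed stage.
\item[(4)] Wait for the jobs of (3) and for the explicit jobs whose range ends with $g$.
\end{enumerate}
\end{minipage}}
\end{center}

The algorithm treats the simple sets by increasing cardinality. For each $(W,M)$ it executes all plans and stores the shortest result that is a feasible schedule of $W$. One feasible plan puts all jobs into $E_1$. The running time is polynomial for fixed $m,\sigma,\eps$.

\subsection{Assigning the Loose Jobs via EDF}

Call a skeleton \emph{consistent} if it satisfies two conditions. First, $r_j<d_j$ for all loose jobs. Second, whenever $i\prec j$ are non-loose and not in the same core, the last stage of $i$ is before the first stage of $j$.

Give each stage a \emph{demand} $\varphi_g\in[0,\infty]$, which is zero unless $g$ is mixed and $M_g\ne\empty\emptyset$. A \emph{fractional assignment} distributes parts of each loose job $j$ to stages $g$ with $r_j<g<d_j$, so that stage $g$ receives volume at most $\varphi_g$.

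\begin{lemma}\label{lem:edf}
A consistent skeleton with demands extends to a feasible plan with the following properties.
\begin{enumerate}
\item[a)] Suppose that all demands are finite, all loose jobs have size at most $q$, and some fractional assignment has total volume at least $\sum_g\varphi_g-x$. Then $\sum_g|p(F_g)-\varphi_g|\le x+2Nq$.
\item[b)] If $\varphi_g=\infty$ and all other demands vanish, then $F_g$ contains all loose jobs with $r_j<g<d_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the loose jobs by $d_j$, breaking ties by index. For $g=1,\dots,N$, fill stage $g$ in this order with the unassigned parts of jobs with $r_j<g<d_j$, until its demand is met or no such part is left. Put $j$ into $F_g$ if its last part is assigned in stage $g$, and into $E_{d_j}$ if it is never completely assigned. The contiguity requirement and b) are immediate.

This is Glover's rule~\cite{Glo67}, and it maximizes the assigned volume. Indeed, consider a maximum assignment that agrees with the rule before stage $g$, but gives stage $g$ less of some job $j$. Then stage $g$ has spare room, or contains a part of a job $i$ that is later in the order. We can move a part of $j$ into stage $g$ and send the displaced part of $i$ to where that part of $j$ was, because $d_j\le d_i$. Repeating this turns the assignment into that of the rule. Each stage leaves at most one job newly split, so a) follows.

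It remains to check feasibility. Since $r_j<d_j$, the position of a loose job respects all its relations to non-loose jobs. If $i\prec j$ are both loose, then $r_i\le r_j$ and $d_i\le d_j$. If $j\in E_{d_j}$, then $i$ is placed no later than that set. If $j\in F_g$, then either $d_i\le g$, or $i$ is eligible in stage $g$ and comes before $j$ in the order. Again $i$ is placed no later than $j$. Finally, if $E_g\ne\emptyset$, then $g=N+1$, or $W_g\neq\emptyset$, or the range of an explicit job begins with $g$. In each case a machine is available in step (1).
\end{proof}

\section{Step (4) --- Accounting for the Lost Time}\label{sec:account}

Put $\xi=1/(52C_0)$. For a time span $\tau$ and a volume $v$, define the \emph{budget}
\[
\Psi_M(\tau,v)=\tau+(1-\xi)\,\frac{v}{s(M)} .
\]
It is additive in $(\tau,v)$, and direct calculation shows that
\begin{align}
\tfrac34\Delta+v/s(M)&\le\Psi_M(\Delta,v)&&\text{if }v\le13C_0s(M)\Delta,\label{eq:gain}\\
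\Psi_{M'}(\tau,v)&\le\Psi_M\big(\tau,\,v+s(M\setminus M')\tau\big)&&\text{if }\emptyset\ne M'\subseteq M\text{ and }v\le s(M')\tau.\label{eq:fewer}
\end{align}
Theorem~\ref{thm:tech} is the case $W=J$ of the following lemma.

\begin{lemma}\label{lem:main}
There is a constant $C=C(m,\sigma)$ such that every simple set $W$ that has a schedule of length at most $\tau$ on $M$ satisfies
\begin{equation}\label{eq:ind}
f(W,M)\le\Psi_M(\tau,p(W))+C\eps\,p(W).
\end{equation}
\end{lemma}

We call the given schedule the reference. The proof uses two kinds of plans. The first cuts the reference at a prescribed time. The second handles a short interval that contains jobs of the highest band.

\subsection{Making One Cut}

\begin{lemma}\label{lem:cut}
Let $W$ be simple, with a reference on $M$ within $[a,b]$. Let $t\in(a,b)$ and $q>0$ be such that all $j\in W$ satisfy
\[
p_j\le q+\eps\cdot\mathrm{dist}(t,I_j)\qquad\text{and}\qquad p_j\le q\Lambda/\gamma .
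\]
Then $[a,b]$ can be divided into four intervals, none with $t$ in its interior, such that the following holds. Three of them contain the reference executions of disjoint simple sets $V_1,V_2,V_3\subseteq W$, respectively. If $\Delta$ is the length of the fourth and $z=p(W\setminus(V_1\cup V_2\cup V_3))$, then
\[
f(W,M)\le\sum_{i=1}^3f(V_i,M)+\Psi_M(\Delta,z)+O(\eps z+q/\eps).
\]
\end{lemma}

\begin{proof}
All bottoms and tops in this proof use the parameters $K=1/\eps$ and $q$. We take $D\ge(1+\Lambda/\gamma)/\eps$. Let $B^-$ be the top of the set of jobs that end by $t$, and let $V_1$ be the rest of this set. Let $R_0$ be the set of jobs that start at $t$ or later, and let $B_0$ be its bottom. We assume that $p(B^-)\le p(B_0)$; otherwise we use the mirror image of the construction below.

\emph{Choosing the intervals.} Put $t_0=t$. Given $t_i$, $R_i$ and $B_i$, choose $t_{i+1}\in[t_i,b]$ so that the work done by the reference on $B_i$ after time $t_{i+1}$ equals $C_0s(M)(t_{i+1}-t_i)$. Such a time exists by continuity. Let $R_{i+1}$ consist of the jobs in $R_i\setminus B_i$ that start at $t_{i+1}$ or later, and let $B_{i+1}$ be its bottom. Stop at the first index $e$ with $p(B_{e+1})\le2p(B_e)$, and put $\Delta=t_{e+1}-t_e$. We have
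\[
C_0s(M)\Delta\le p(B_e)\le(C_0+1)s(M)\Delta .
\]
The sizes $p(B_i)$ at least double up to index $e$. Hence $B^-,B_0,\dots,B_{e+1}$ have total size at most $5p(B_e)$, and $t_e-t\le p(B_e)/(C_0s(M))\le2\Delta$.

\emph{The skeleton.} Let $Q$ be the set of all jobs of $W$ that are executed within $[t,t_e]$, and let $P$ consist of the jobs in $R_e\setminus B_e$ that end by $t_{e+1}$. Both sets are convex. Let $V_2$ and $P^\circ$ be the results of trimming them, and put $V_3=R_{e+1}\setminus B_{e+1}$. The sets $V_1,V_2,P^\circ,V_3$ are simple, because $V_1$ is an ideal and $V_3$ is a filter of $W$. They are the cores of four stages, of which only the third is mixed. There are no explicit jobs. If some $V_i$ equals $W$, the lemma is trivial, so assume otherwise.

Write $X(u)$ for the set of jobs of $W$ that run at $u$. In the sequence
\[
V_1,\ \ B^-,\ \ X(t),\ \ Q,\ \ R_0\setminus(Q\cup R_e),\ \ B_e,\ \ P,\ \ X(t_{e+1})\cap(R_e\setminus B_e),\ \ B_{e+1},\ \ V_3
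\]
the sets partition $W$, and no job precedes a job of an earlier set. This remains true when $Q$ and $P$ are replaced by their bottom, trimmed part and top. So the skeleton is consistent.

\emph{Volumes and heights.} Every job of $R_0\setminus(Q\cup R_e)$ lies in $X(t_e)$ or in some $B_i$ with $i<e$. The jobs in $X(t)\cup X(t_e)\cup X(t_{e+1})$ have total size at most $3m(q+3\eps\Delta)=O(q+\eps z)$, as $\Delta\le p(B_e)\le z$. The rest of the volume counted by $z$ is at most
\[
5p(B_e)+3s(M)\Delta\le13C_0s(M)\Delta .
\]
Each of $B^-$, $B_e$, $B_{e+1}$ and the four sets removed by trimming has height at most $\eps z+q$. Among the sets $B_i$ with $i<e$, those with $p(B_i)\ge q/\eps$ have height at most $2\eps\,p(B_i)$, and the others have total size at most $2q/\eps$. So the set of all loose jobs has height $O(\eps z+q/\eps)$.

\emph{The plan.} Apply Lemma~\ref{lem:edf}.b with infinite demand for the third stage. A job of $B_e$ that ends after $t_{e+1}$ has no predecessor in $P^\circ\cup V_3$ and no successor in $V_1\cup V_2\cup P^\circ$. Thus it belongs to $F_3$, and $p(F_3)\ge C_0s(M)\Delta$. By Lemmas~\ref{lem:list} and~\ref{lem:mix}, the plan has length at most
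\[
\sum_if(V_i,M)+\tfrac34\Delta+\frac{z}{s(M)}+O(\eps z+q/\eps).
\]
Now apply~\eqref{eq:gain}.
\end{proof}

\subsection{Placing the Large Jobs}

Fix a threshold $\beta$, and call the jobs of its band \emph{large}. While a large job runs, the smaller jobs have fewer machines. We therefore have to keep the volume of loose jobs close to where the reference has it.

\begin{lemma}\label{lem:large}
Let $W$ be simple, with a reference on $M$ in an interval of length $\tau\le\lambda\beta$. Suppose that $W$ consists of a nonempty set $H$ of large jobs and of jobs of size at most $q=\gamma\beta$. If~\eqref{eq:ind} holds for all simple subsets of $W\setminus H$ and all machine sets, then
\[
f(W,M)\le\Psi_M(\tau,p(W))+C\eps\,p(W\setminus H)+O(\eta\tau+\mu|H|q),
\]
where the last term does not depend on $C$.
\end{lemma}

\begin{proof}
Put $\bar N=3\mu|H|$. We trim with the parameters $K=p(W)/q$ and $q/\bar N$. Both $K$ and $\bar N$ are bounded in terms of $m,\sigma,\eps$, because $p(W)\le m\sigma\lambda\beta$ and $|H|\le m\sigma\lambda$. So we may take $D\ge K(1+\bar N)$.

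\emph{Cells.} We define nested partitions of the interval into \emph{cells}, at levels $\ell=0,\dots,1/\eta$. Cells of length zero are allowed. Each cell has a core. Let $N_\ell$ be the number of cells at level $\ell$, and let $U_\ell$ be the set of jobs in $W\setminus H$ that lie in no core of that level.

At level $0$ we cut at the start and end of every large job, so $N_0\le3|H|$. The jobs of $W\setminus H$ executed within a cell form a convex set, and trimming it gives the core.

To pass from level $\ell$ to level $\ell+1$, divide each cell into as few \emph{pieces} as possible of length at most $\eta\tau/N_\ell$, using at least one. For a piece $\pi$, let $M_\pi$ be the set of machines that run no large job during $\pi$, and let $\varphi_\pi\le s(M_\pi)|\pi|$ be the work done on $U_\ell$ during $\pi$. Divide $\pi$ into two cells, the first of length $\varphi_\pi/(C_0s(M_\pi))$, or of length $0$ if $M_\pi=\emptyset$. The core of a new cell is obtained by trimming the set of those jobs from the core of its parent that are executed within the new cell.

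We have $2N_\ell\le N_{\ell+1}\le4N_\ell/\eta$. So each level has at most $\bar N$ cells, and all levels together have at most $2\bar N$. The sets removed by trimming have total height at most $p(W)/K+4q=5q$. Every other job that drops out of the cores runs at a cell boundary, and these jobs have total size $O(\bar Nq)$. The sets $U_\ell$ are increasing, so we can fix $\ell<1/\eta$ with
\[
p(U_{\ell+1}\setminus U_\ell)\le\eta\,p(W)=O(\eta\tau).
\]

\emph{The skeleton.} The stages are the cells of level $\ell+1$, with their cores. In each piece $\pi$, the first cell is mixed and has demand $\varphi_\pi$, and the second is recursive. The large jobs are explicit and keep their reference machines and cells. The set of loose jobs is $U_{\ell+1}$.

Consider a loose job $j$ and the level at which it dropped out. If $j$ was in the bottom removed in some cell, then it has no predecessor in the core of that cell. So all its non-loose predecessors lie in stages before the left boundary of the cell, and all its non-loose successors lie in stages after it. If $j$ was in a top, the right boundary has this property. If $j$ runs at a boundary, that boundary has it. Hence the skeleton is consistent. Moreover, for $j\in U_\ell$ one of the $N_\ell+1$ boundaries of level $\ell$ lies between stage $r_j$ and stage $d_j$.

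\emph{Meeting the demands.} The demands add up to $p(U_\ell)$. We check Hall's condition for a subset $U'\subseteq U_\ell$. By the previous paragraph, the union of the real intervals $(r_j,d_j)$ over $j\in U'$ has at most $N_\ell+1$ components. The reference executes the jobs of a component $(r,d)$ within the stages $r,\dots,d$. So their total size is at most the sum of $\varphi_\pi$ over the pieces that contain one of these stages. For all but at most two of these pieces, the mixed stage $g$ satisfies $r<g<d$, and then some job of $U'$ is eligible for it. Thus $p(U')$ exceeds the total demand of the stages that $U'$ may use by at most
\[
2(N_\ell+1)\cdot s(M)\,\eta\tau/N_\ell=O(\eta\tau).
\]
By the max-flow min-cut theorem, some fractional assignment has volume $p(U_\ell)-O(\eta\tau)$. Lemma~\ref{lem:edf}.a gives a plan with $\sum_g|p(F_g)-\varphi_g|=O(\eta\tau+\bar Nq)$. By the choice of $\ell$, the sets $E_g$ then have total size $O(\eta\tau+\bar Nq)$, which also bounds the time spent on them. In addition, $\sum_gh(F_g)\le5q\bar N+O(\bar Nq)$.

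\emph{The length.} For a piece $\pi$, let $v_\pi$ be $\varphi_\pi$ plus the sizes of its two cores. These are disjoint amounts of work done during $\pi$, so $v_\pi\le s(M_\pi)|\pi|$. If $M_\pi\neq\emptyset$, apply Lemma~\ref{lem:mix} and~\eqref{eq:gain} to the mixed stage $g$, and apply~\eqref{eq:ind} to the recursive stage. Their cores and $F_g$ together take time at most $\Psi_{M_\pi}(|\pi|,v_\pi)$, plus the error
\[
h(F_g)+|p(F_g)-\varphi_g|+C\eps\,p(W_{g+1}).
\]
By~\eqref{eq:fewer} it suffices to reserve the time $\Psi_M(|\pi|,v_\pi+s(M\setminus M_\pi)|\pi|)$, plus this error, for the piece. This is also sufficient if $M_\pi=\emptyset$. The reserved time is at least $|\pi|$, so every large job finishes within its range. Executing the plan without such reservations is no slower.

Finally, $\sum_\pi v_\pi\le p(W\setminus H)$ and $\sum_\pi s(M\setminus M_\pi)|\pi|=p(H)$. Summing over the pieces proves the lemma.
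\end{proof}

\subsection{The Induction}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We use induction on the number of bands that meet $W$. The empty set is trivial. Let $H$ be the set of jobs of $W$ in its highest band $(\beta,\Lambda\beta]$, and let the reference lie in $[0,\tau]$.

Let $\mathcal V$ be the set of times at distance less than $p_j/\eps$ from $I_j$ for some $j\in H$. It is open, has at most $|H|$ components, and has measure at most $3p(H)/\eps$. We mark two kinds of times.
\begin{itemize}
\item We mark the endpoints of the components. They satisfy the size conditions of Lemma~\ref{lem:cut} with $q=\gamma\beta$.
\item Within each component we mark times at spacing $\lambda\beta$. There are at most $3p(H)/(\eps\lambda\beta)$ of them, and they satisfy the size conditions with $q=\Lambda\beta$.
\end{itemize}
Start with $W$ and the interval $[0,\tau]$. Whenever the interval of a current set has a mark in its interior, apply Lemma~\ref{lem:cut} at that mark and continue with $V_1,V_2,V_3$. Each mark is used at most once. Since $|H|\beta\le p(H)$, the errors $O(q/\eps)$ add up to
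\[
O\Big(\frac{|H|\gamma\beta}{\eps}+\frac{p(H)}{\eps\lambda\beta}\cdot\frac{\Lambda\beta}{\eps}\Big)=O(\eps)\,p(H).
\]

Consider the sets that remain at the end. If such a set contains no job of $H$, the induction hypothesis applies to it. Otherwise its interval lies in the closure of $\mathcal V$ and has length at most $\lambda\beta$, so Lemma~\ref{lem:large} applies. The last error terms of these applications add up to
\[
O\big(\eta\,p(H)/\eps+\mu|H|\gamma\beta\big)=O(\eps)\,p(H).
\]

The final intervals, together with the fourth intervals of all cuts, partition $[0,\tau]$. The final sets, together with the set $Z$ of jobs removed by the cuts, partition $W$. So the budgets add up to $\Psi_M(\tau,p(W))$. The errors add up to at most
\[
C'\eps\,p(H\cup Z)+C\eps\,p\big(W\setminus(H\cup Z)\big),
\]
where $C'$ depends only on $m$ and $\sigma$. Taking $C=C'$ completes the induction.
\end{proof}

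This proves Theorem~\ref{thm:tech}, and with it Theorem~\ref{thm:main}.

\section{Total Weighted Completion Time}

We combine Theorem~\ref{thm:load} with the geometric time horizons of Hall, Schulz, Shmoys and Wein~\cite{HSSW97}. We also use their polynomial-time $2$-approximation for $1\mid\mathrm{prec}\mid\sum w_jC_j$.

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $C_j^*$ be the completion times of an optimal schedule, and let $\OPT$ now denote its cost. A single machine of speed $S$ that runs the jobs in the order of the $C_j^*$ completes each $j$ by time $C_j^*$. So we can compute a schedule for this single machine whose completion times $\bar C_j$ satisfy $\sum_jw_j\bar C_j\le2\OPT$. Put $\theta_j=\max\{C_j^*,\bar C_j\}$, so that $\sum_jw_j\theta_j\le3\OPT$. Let $\eps=1/100$ and $K=m/\eps^2$.

For a horizon $T$, let $J_T$ be the set of jobs $j$ with $\bar C_j\le T$ such that $j$ and all its predecessors have size at most $ST$. This is an ideal of $J$ with $p(J_T)\le ST$. It contains the ideal $I=\{j:\theta_j\le T\}$. Let $B$ be the bottom of $J_T\setminus I$ with parameters $K$ and $q=ST/K$, so that $h(B)\le2ST/K$.

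The set $I$ can be scheduled in time $T$. By Lemma~\ref{lem:list}, list scheduling $B$ on the machines of speed at least $\eps S/m$ takes time at most $(1+4\eps)T$. So Theorem~\ref{thm:load} schedules $I\cup B$ in time at most $(3+5\eps)T$. Moreover, $I\cup B=J_T\setminus\up X$ for a set $X$ of at most $K(K+1)$ jobs. We try all such $X$ and keep a heaviest ideal $J_T\setminus\up X$ whose computed schedule has length at most $(3+5\eps)T$. The jobs outside this ideal have weight at most $w(\{j:\theta_j>T\})$.

Do this for $T=2^i$, starting with an $i$ such that $2^{i-1}<\min_j\bar C_j$, until all jobs of positive weight are covered. This takes polynomially many rounds. Concatenate the schedules, omit jobs that have already run, and append any remaining jobs. The cost is at most
\[
\sum_i(3+5\eps)\,2^i\,w(\{j:\theta_j>2^{i-1}\})\le4(3+5\eps)\sum_jw_j\theta_j\le37\,\OPT.\qedhere
\]
\end{proof}

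\section{Conclusion and open problems}

For every fixed number of related machines, the makespan can be approximated within a constant below $2$. It would be interesting to know the best possible constant. Our algorithm gives up the holes that loose jobs leave in an optimal schedule, and a ratio close to $1$ seems to require matching job sizes to these holes. A second question concerns the running time. Our exponents grow with $m$, and we do not know whether any constant ratio can be achieved in time $g(m)\cdot n^{O(1)}$.

\end{document}
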